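\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\hto}{\rightsquigarrow}

\begin{document}

\title{The topological Hedetniemi conjecture fails for every nontrivial finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

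\begin{abstract}
The topological Hedetniemi conjecture predicts that the mapping index of a product of two finite free $G$-complexes is the smaller of their indices. It has remained open for cyclic $p$-groups and generalized quaternion $2$-groups, including the original case $G=\Z/2$. We disprove it for all these groups, even in its weak form: for every $n\geq4$ there are two complexes of index $n$ whose product has index at most $3$. The constant $3$ is best possible. For $\Z/2$ we also show that the conjecture fails at $n=3$, the smallest possible value.
\end{abstract}

\maketitle

\section{Introduction}

Hedetniemi \cite{Hed} conjectured in 1966 that the categorical product of two graphs needs as many colours as the factor that needs fewer. Shitov \cite{Shi} refuted this. Raanes \cite{Raa} has recently shown that the chromatic number of the product can even stay bounded while those of both factors grow (see also the correction noted in \cite{Zei}). This paper concerns a topological relative of the conjecture which survived both results.

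Let $G$ be a nontrivial finite group, and let $E_nG$ be the join of $n+1$ copies of $G$. The \emph{mapping index} $\ind\cK$ of a finite free $G$-simplicial complex $\cK$ is the least $n$ for which there is a $G$-map, that is, a continuous equivariant map, $\cK\to E_nG$. Products carry the diagonal action, so the projections give $\ind(\cK\times\cL)\leq\min\{\ind\cK,\ind\cL\}$. Matsushita \cite{Mat} and Wrochna \cite{Wro} found that Hedetniemi's conjecture would force equality for $G=\Z/2$, and Wrochna conjectured that equality holds.

Following Bui and Daneshpajouh \cite{BD}, call $G$ \emph{nice} if it is a cyclic $p$-group or a generalized quaternion $2$-group. Equivalently, $G$ has only one subgroup of prime order. For each group that is not nice, they constructed two complexes of index $1$ with a product of index $0$. For the other groups they proposed the following extension of Wrochna's conjecture.

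\begin{conjecture}[\cite{Wro,BD}]\label{conj}
If $G$ is nice, then $\ind(\cK\times\cL)=\min\{\ind\cK,\ind\cL\}$ for all finite free $G$-simplicial complexes $\cK$ and $\cL$.
\end{conjecture}

In terms of the \emph{topological Poljak--R\"odl function} \cite{Dan}
\[
T_G(n)=\min\{\ind(\cK\times\cL):\ind\cK=\ind\cL=n\},
\]
the conjecture says that $T_G(n)=n$. It is known that $T_G(1)=1$ for nice groups \cite{BD} and that $T_{\Z/2}(2)=2$ \cite{Mat,Wro}. Daneshpajouh, Karasev and Volovikov \cite{DKV} proved the analogue for the homological index of $\Z/2$-spaces. The strongest negative result so far is due to Daneshpajouh \cite{Dan}: if $G$ is not nice, then $T_G(n)=0$ for all $n$. He asked whether, for nice groups, at least the weak form $T_G(n)\to\infty$ is true. Our main result is that it never is.

\begin{theorem}\label{thm:main}
Let $G$ be a nice group and $n\geq4$. There are finite free $G$-simplicial complexes $\cK,\cL$ with $\ind\cK=\ind\cL=n$ and $\ind(\cK\times\cL)\leq3$.
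\end{theorem}

The constant $3$ cannot be lowered for any nice group.

\begin{theorem}\label{thm:sharp}
Let $G$ be a nice group and let $\cK,\cL$ be finite free $G$-simplicial complexes. If $\ind(\cK\times\cL)\leq2$, then $\min\{\ind\cK,\ind\cL\}\leq4|G|$.
\end{theorem}

Together with \cite{Dan}, this determines the eventual behaviour of $T_G$ for every $G$:
\[
T_G(n)=\begin{cases}3&\text{if $G$ is nice},\\0&\text{otherwise},\end{cases}\qquad\text{for all }n>4|G|.
\]
For the group in the original conjecture we also settle the one value of $n$ left undecided by Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:three}
There are finite free $\Z/2$-simplicial complexes $\cK,\cL$ with $\ind\cK=\ind\cL=3$ and $\ind(\cK\times\cL)=2$. Hence $T_{\Z/2}(n)=n$ if and only if $n\leq2$.
\end{theorem}

By \cite[Theorem 3]{BD}, the two cross-index conjectures of that paper fail as well. Another consequence concerns joins. Csorba \cite[Section 3.7]{Cso} asked whether the gap in the inequality $\ind(\cK*\cL)\leq\ind\cK+\ind\cL+1$ can be arbitrarily large. Daneshpajouh \cite{Dan} observed that it can whenever $T_G$ is bounded, so we obtain a positive answer.

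\begin{corollary}\label{cor}
For every $G$ and every $n\geq4$ there are finite free $G$-simplicial complexes with $\ind\cK=\ind\cL=n$ and $\ind(\cK*\cL)\leq n+4$.
\end{corollary}

The constructions in \cite{BD,Dan,Raa} play two subgroups of prime order against each other, which is impossible in a nice group. We play two kinds of obstruction against each other instead. The factor $\cK$ has large index because of Miller's theorem on the Sullivan conjecture \cite{Mil}, used in the manner of Neisendorfer \cite{Nei} and McGibbon \cite{McG}. The factor $\cL$ has large index because of complex $K$-theory, as do the projective spaces studied by Stolz \cite{Sto}. Bousfield's $v_1$-periodic localization separates the two obstructions. The passage to function spaces parallels the use of exponential graphs in work on Hedetniemi's conjecture. Our complexes come from compactness arguments, and we give no bound on their size.

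Section~\ref{sec:loops} reduces the construction of counterexamples to a Borsuk--Ulam type statement about one space of loops. Section~\ref{sec:proofs} contains the proofs of the results above, and Section~\ref{sec:open} lists what remains open.

\section{Filled loops: a source of counterexamples}\label{sec:loops}

We use three standard facts about the index; see \cite[Chapters 5 and 6]{Mato}. First, a free $G$-complex of dimension at most $n$ has a $G$-map to every $(n-1)$-connected $G$-space. Second, no $n$-connected $G$-complex has a $G$-map to $E_nG$ (Dold's theorem). Third, $\ind(\cK_1\cup\cK_2)\leq\ind\cK_1+\ind\cK_2+1$ for invariant subcomplexes. Also, a complex of index at least $n$ has a skeleton of index exactly $n$ \cite[Remark 2]{BD}.

In this section $p$ is a prime and $G=\Z/p$ is the group of $p$-th roots of unity, with generator $\zeta=e^{2\pi\mathrm i/p}$ and tautological character $\chi$. It acts by rotations on the unit circle $C$ and the unit disc $D$. On spaces of maps it acts by conjugation.

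We write $Z\langle m\rangle$ for the $m$-connected cover of the base point component of $Z$. We write $\tau_3Z$ for the third Postnikov section, $\widehat Z$ for the Bousfield--Kan $p$-completion \cite{BK}, and $Z_{hG}$ for the Borel construction. We take functorial models of $\tau_3Z$ and $\widehat Z$, so that they inherit group actions. Spaces are replaced by CW approximations where necessary. For $G$-spaces, $Z\hto Z'$ means that there is a map $Z_{hG}\to Z'_{hG}$ over $BG$. Equivalently, the space of homotopy fixed points $\Map(Z,Z')^{hG}$ is nonempty.

We rely on two results from homotopy theory. The first is a consequence of Miller's theorem.

\begin{known}[McGibbon \cite{McG}]\label{thm:A}
If $Z$ is a simply connected infinite loop space and $V$ is a finite simply connected complex, then the space of based maps $\Map_*(Z,\widehat V)$ is weakly contractible.
\end{known}

For the second, fix a Moore space $M=S^{r-1}\cup_pe^r$ with $r$ large and an Adams map $v\colon\Sigma^qM\to M$, which induces an isomorphism in $K$-theory. By increasing $r$ we may assume that the cofibre $A$ of $v$ is a suspension. The \emph{$v_1$-periodic homotopy groups} of a based space $Z$ are obtained from the groups $[\Sigma^iM,Z]$ by inverting $v$. They are unchanged by passing to connected covers, and a fibration gives a long exact sequence of them.

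Let $L_1^f$ be the functor of $p$-localization followed by $A$-nullification. For simply connected $Z$, the space $L_1^fZ$ is simply connected and $\Map_*(A,L_1^fZ)$ is weakly contractible. It is built from $Z_{(p)}$ by repeatedly coning off maps from suspensions of the finite complex $A$. So it has countable homotopy groups when $Z$ is finite.

\begin{known}[Bousfield {\cite[4.6 and 4.8]{Bou}}; see also {\cite[Section 3]{BHM}}]\label{thm:B}
Let $Z$ be simply connected.
\begin{enumerate}
\item The map $Z\to L_1^fZ$ induces isomorphisms on rational and on $v_1$-periodic homotopy groups.
\item If the homotopy groups of $Z$ are torsion and its $v_1$-periodic homotopy groups vanish, then its reduced $p$-local complex $K$-homology vanishes.
\end{enumerate}
\end{known}

Part (2), for spaces that are only simply connected, is the case $n=1$ of \cite[Proposition 3.4]{BHM}.

Fix a finite simply connected complex $V$. Call a space $Z$ \emph{negligible} if the inclusion of the constant maps $\widehat V\to\Map(Z,\widehat V)$ is a weak equivalence. Spaces with trivial reduced mod $p$ homology are negligible. By Theorem~\ref{thm:A}, so are simply connected infinite loop spaces, among them all $K(\pi,n)$ with $n\geq2$. The total space of a fibration is the homotopy colimit of its fibres, which gives Zabrodsky's lemma:
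\begin{equation}\label{eq:zab}
\text{if all homotopy fibres of $E\to B$ are negligible, then }\Map(B,\widehat V)\simeq\Map(E,\widehat V).
\end{equation}
In particular, a connected space with a negligible loop space is negligible. By induction along the Postnikov tower, a simply connected space $Z$ is negligible as soon as some $Z\langle m\rangle$ is.

\begin{proposition}\label{prop:negligible}
If $R$ is simply connected and $\Map_*(A,R)$ is weakly contractible, then $\Omega^2(R\langle3\rangle)$ is negligible.
\end{proposition}

\begin{proof}
Put $W=\Map_*(\Sigma M,R)$. The cofibre sequence $A\to\Sigma^{q+1}M\to\Sigma M$ shows that $W\simeq\Omega^qW$. Hence $W$ is an infinite loop space. It is also the homotopy fibre of the $p$-th power map of $\Omega^rR$.

Let $Z=(\Omega^rR)\langle2\rangle$, and let $Z'$ be the homotopy fibre of the $p$-th power map of $Z$. Then $Z'$ is simply connected and $Z'\langle2\rangle\simeq W\langle2\rangle$, so $Z'$ is negligible. By \eqref{eq:zab}, the $p$-th power map induces a self-equivalence of $\Map(Z,\widehat V)$. Therefore $\Map(Z,\widehat V)\simeq\Map(Z[1/p],\widehat V)$, where $Z[1/p]$ is the mapping telescope of the power map. This telescope is simply connected with uniquely $p$-divisible homotopy groups, so its reduced mod $p$ homology is trivial. Thus $Z$ is negligible.

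Since $Z=\Omega^r(R\langle r+2\rangle)$, delooping $r-2$ times shows that $\Omega^2(R\langle r+2\rangle)$ is negligible. This is a connected cover of the simply connected space $\Omega^2(R\langle3\rangle)$.
\end{proof}

The next two propositions extract finite complexes from large $G$-spaces.

\begin{proposition}\label{prop:compact}
Let $V$ be a finite simply connected $G$-complex, and let $X$ be a $G$-space with countably many components and countable homotopy groups. Suppose that every finite free $G$-complex with a $G$-map to $X$ also has one to $V$. Then $X\hto\widehat V$.
\end{proposition}

\begin{proof}
The space $X_{hG}$ is weakly equivalent to a countable simplicial complex. So we may replace $X$ by an increasing union of finite free $G$-complexes $\cK_1\subset\cK_2\subset\cdots$. Taking Postnikov sections of the Bousfield--Kan tower, write $\widehat V$ as the homotopy limit of a tower of $G$-spaces $V_i$, each with finitely many nonzero homotopy groups, all finite. Then $\Map(X,\widehat V)^{hG}$ is the homotopy limit of the tower of spaces $\Map(\cK_i,V_i)^{hG}$. Each of these is nonempty and has finitely many components. Hence there is a compatible choice of components, and the homotopy limit is nonempty.
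\end{proof}

\begin{proposition}\label{prop:K}
Let $Y$ be a path-connected $G$-space whose homotopy groups, including $\pi_1$, are torsion and whose $v_1$-periodic homotopy groups vanish. Then there are finite free $G$-complexes of arbitrarily large index with $G$-maps to $Y$.
\end{proposition}

\begin{proof}
Let $K_*$ denote $p$-local complex $K$-homology, and put $\Gamma=\pi_1(Y_{hG})$. The homotopy fibre of $Y_{hG}\to B\Gamma$ is the universal cover of $Y$. By Theorem~\ref{thm:B}(2) we get $K_1(Y_{hG})\cong K_1(B\Gamma)$. The torsion group $\Gamma$ maps onto $G$, so it has a finite cyclic $p$-subgroup $H$ that maps onto $G$. Consequently the image $I$ of $K_1(Y_{hG})$ in $K_1(BG)$ contains the image of $K_1(BH)$.

The latter image is infinite. Indeed, the reduced $K$-homology of $BH$ and $BG$ is $p$-torsion, so the universal coefficient theorem gives $\widetilde K^0(BH)\cong\operatorname{Ext}(K_1(BH),\Z)$, and likewise for $G$. If the image were finite, then $\widetilde K^0(BG)\to\widetilde K^0(BH)$ would have finite image. But $\chi-1$ maps to an element of infinite order, because the representation ring of a $p$-group embeds in the $K$-theory of its classifying space \cite{Ati}.

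Every class in $K_1(Y_{hG})$ comes from $\cL/G$ for some finite free $G$-complex $\cL$ with a $G$-map to $Y$. If all such $\cL$ had index at most $n$, then $I$ would lie in the image of $K_1(E_nG/G)$. That image is a finitely generated submodule of the torsion module $K_1(BG)$, and hence finite. This is a contradiction.
\end{proof}

\begin{definition}
For a $G$-map $\rho\colon S\to Z$, the $G$-space of \emph{loops in $S$ filled in $Z$} is
\[
N(S,Z)=\{(f,\bar f)\in\Map(C,S)\times\Map(D,Z):\bar f|_C=\rho f\}.
\]
We abbreviate $N(S)=N(S,\tau_3S)$.
\end{definition}

\begin{proposition}\label{prop:key}
Let $S$ and $V$ be finite simply connected $G$-complexes with $N(S)\not\hto\widehat V$. Then there is a finite free $G$-complex $\cK$ with the following properties.
\begin{enumerate}
\item There is no $G$-map $\cK\to V$.
\item For every $n$ there are a finite free $G$-complex $\cL$ with $\ind\cL\geq n$ and a $G$-map $\cK\times\cL\to S$.
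\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho\colon S\to R=L_1^fS$ be the natural map, which is a $G$-map by functoriality. Put $X=N(S,R)$.

\emph{The first factor.} A homotopy fibre of $X\to N(S,\tau_3R)$ is the space of lifts to $R$ of a disc in $\tau_3R$, with the lift prescribed on the boundary. It is therefore equivalent to $\Omega^2(R\langle3\rangle)$. By Proposition~\ref{prop:negligible} and \eqref{eq:zab}, the $G$-map
\[
\Map(N(S,\tau_3R),\widehat V)\longrightarrow\Map(X,\widehat V)
\]
is a weak equivalence, and so it is one on homotopy fixed points. Thus $X\hto\widehat V$ would imply $N(S)\to N(S,\tau_3R)\hto\widehat V$, contrary to the hypothesis. The space $X$ has countably many components and countable homotopy groups. So Proposition~\ref{prop:compact} gives a finite free $G$-complex $\cK$ with no $G$-map to $V$ and with a $G$-map $\cK\to X$, which we write as $x\mapsto(f_x,\bar f_x)$.

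\emph{The second factor.} Replace $\rho$ by the fibration
\[
\pi\colon\widetilde S=\{(s,\omega)\in S\times R^{[0,1]}:\omega(0)=\rho(s)\}\longrightarrow R,\qquad\pi(s,\omega)=\omega(1).
\]
Its fibre $F$ is connected. By Theorem~\ref{thm:B}(1), the homotopy groups of $F$ are torsion and its $v_1$-periodic homotopy groups vanish. Consider the $G$-space of lifts
\[
Y'=\{y\colon\cK\to\widetilde S:\ \pi y(x)=\bar f_x(0)\text{ for all }x\in\cK\}.
\]
The radii of the fillings provide a circle of lifts:
\[
C\longrightarrow Y',\qquad z\longmapsto\Bigl(x\mapsto\bigl(f_x(z),\ t\mapsto\bar f_x((1-t)z)\bigr)\Bigr).
\]
This map is equivariant, since $f_{gx}(gz)=gf_x(z)$ and $\bar f_{gx}(gz)=g\bar f_x(z)$. Hence the path component $Y$ of $Y'$ that contains its image is $G$-invariant.

Now forget the action, fix a base point in $Y$, and build $\cK$ one cell at a time. Attaching a $d$-cell gives a restriction fibration between spaces of lifts, whose fibre through the base point is equivalent to $\Omega^dF$. There are finitely many cells. So the long exact sequences show that $Y$ has torsion homotopy groups and vanishing $v_1$-periodic homotopy groups. Proposition~\ref{prop:K} gives a $G$-map $\cL\to Y$ with $\ind\cL\geq n$. Evaluation yields the required $G$-map
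\[
\cK\times\cL\longrightarrow\cK\times Y\longrightarrow\widetilde S\longrightarrow S.\qedhere
\]
\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

For Theorem~\ref{thm:main} we apply Proposition~\ref{prop:key} to $S=S^3$. Its hypothesis comes down to the following arithmetic fact. Let $\mathcal O=\Z_p[\zeta]$, where $\Z_p$ denotes the $p$-adic integers.

\begin{lemma}\label{lem:arith}
Let $\omega\in\mathcal O$ be a primitive $p$-th root of unity, let $m\geq1$, and put $k=(p-1)p^m$. In the ring $\mathcal O[y_1,\dots,y_k]/(y_1^2,\dots,y_k^2)$, the element $1-\omega\prod_i(1+y_i)$ does not divide $p^m$.
\end{lemma}

\begin{proof}
Suppose that $u\cdot(1-\omega\prod_i(1+y_i))=p^m$. The second factor becomes invertible when $p$ is inverted, so $u$ is unique and hence symmetric. Write $u=\sum_Ju_{|J|}\prod_{i\in J}y_i$ with $u_0,\dots,u_k\in\mathcal O$. Comparing coefficients shows that $u_n-\omega\sum_i\binom niu_i$ equals $p^m$ for $n=0$ and $0$ for $1\leq n\leq k$. Define an $\mathcal O$-linear functional $\ell$ on polynomials of degree at most $k$ by $\ell(t^n)=u_n$. The equations then say that
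\[
\ell\bigl(f(t)-\omega f(t+1)\bigr)=p^mf(0)
\]
for every such polynomial $f$. Take $h(t)=1-t^k$ and $f(t)=\sum_{a=0}^{p-1}\omega^ah(t+a)$. Then
\[
f(t)-\omega f(t+1)=h(t)-h(t+p)=(t+p)^k-t^k.
\]
All coefficients of this polynomial are divisible by $p^{m+1}$, because $p^m$ divides $k$. Hence $p$ divides $f(0)$. But $f(0)\equiv1\pmod p$ by Fermat's little theorem.
\end{proof}

Let $G=\Z/p$ act on the group $S^3$ of unit quaternions by left multiplication, through $G\subset C\subset S^3$. Let $S(m\chi)$ be the unit sphere of $\mathbb C^m$ with the scalar action.

\begin{lemma}\label{lem:S3}
For every $m\geq2$ we have $N(S^3)\not\hto\widehat{S(m\chi)}$.
\end{lemma}

\begin{proof}
Write $S=S^3$, $N=N(S)$ and $\Lambda S=\Map(C,S)$, so that $\tau_3S=K(\Z,3)$.

\emph{Step 1: $N$ is a circle bundle.} The map $N\to\Lambda S$ has fibre $\Omega^2K(\Z,3)\simeq S^1$. The group $G$ preserves the orientations of $S$ and $D$, so it acts trivially on the fundamental group of this fibre. Hence $N_{hG}\to(\Lambda S)_{hG}$ is fibre homotopy equivalent to the circle bundle of a complex line bundle, with first Chern class $c$, say. The map $N\to\tau_3S$, $(f,\bar f)\mapsto\bar f(0)$, has homotopy fibre $\Map(C,S\langle3\rangle)$, so $N$ is $2$-connected. Therefore $c$ restricts to a generator of $H^2(\Lambda S;\Z)\cong\Z$.

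\emph{Step 2: a finite family of loops.} Put $k=(p-1)p^m$ and $U=(S^2)^k$, and let $G$ permute the factors of $B=U^p$ cyclically. Let $\sigma\colon S^2\to\Omega S$ generate $\pi_2(\Omega S)$, with loops parametrized by $[0,1]$ and based at $1$. Define $w\colon U\to\Omega S$ by the pointwise product $w(a_1,\dots,a_k)=\sigma(a_1)\cdots\sigma(a_k)$. The formula
\[
b(u_0,\dots,u_{p-1})(z)=z\cdot w(u_l)(t),\qquad z=e^{2\pi\mathrm i(l+t)/p},\quad0\leq l<p,\quad0\leq t\leq1,
\]
defines a $G$-map $b\colon B\to\Lambda S$. On each of the $kp$ spheres in $B$ it represents the same generator of $\pi_2(\Lambda S)$.

Let $\lambda$ be the tensor product of the $k$ Hopf line bundles on $U$. Let $G$ act on the external product $\lambda^{\boxtimes p}$ over $B$ by permuting the factors; over the diagonal it then acts trivially. For a suitable sign of $\sigma$, the classes $b^*c$ and $c_1(\lambda^{\boxtimes p})$ agree on $B$. Since $H^1(B)=0$, their difference in $H^2(B_{hG};\Z)$ comes from $BG$. So $b^*c=c_1(\xi)$ with $\xi=\lambda^{\boxtimes p}\otimes\chi^j$ for some $j$, and the unit circle bundle of $\xi$ satisfies $S(\xi)\hto N$.

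If $p$ divided $j$, then $S(\xi)$ would have a fixed point, and $(\tau_3S)_{hG}\to BG$ would have a section. This is impossible, because $H^4(BG;\Z)\neq0$ while $H^4((\tau_3S)_{hG};\Z)$ injects into $H^4(S/G;\Z)=0$. Thus $p\nmid j$, and $G$ acts freely on the closed manifold $S(\xi)$.

\emph{Step 3: $K$-theory.} We use the basic properties of equivariant $K$-theory \cite{Seg}. Suppose that $N\hto\widehat{S(m\chi)}$, so that $S(\xi)\hto\widehat{S(m\chi)}$. The Euler class $(1-\chi)^m$ vanishes on $S(m\chi)$. Completing this sphere does not change the mod $p$ homology of its Borel construction, nor therefore the $p$-adic $K$-theory. So $(1-\chi)^m=0$ in $K^0(S(\xi)/G;\Z_p)=K_G(S(\xi))\otimes\Z_p$. By the Gysin sequence,
\begin{equation}\label{eq:gysin}
(1-\chi)^m=(1-\xi)x\qquad\text{for some }x\in K_G(B)\otimes\Z_p.
\end{equation}
Restricting to the diagonal $U\subset B$ and evaluating characters at $\zeta$ gives a ring homomorphism
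\[
\Phi\colon K_G(B)\otimes\Z_p\longrightarrow K(U)\otimes\mathcal O=\mathcal O[\beta_1,\dots,\beta_k]/(\beta_1^2,\dots,\beta_k^2),
\]
where $1+\beta_i$ is the class of the $i$-th Hopf bundle. Put $y_i=p\beta_i$. Then $\Phi(\chi)=\zeta$ and
\[
\Phi(\xi)=\zeta^j\prod_i(1+\beta_i)^p=\zeta^j\prod_i(1+y_i).
\]

We claim that the image of $\Phi$ lies in the $\mathcal O$-subalgebra generated by the $y_i$. The product cell structure of $B$ has one cell $\mathbb C^I$ for each subset $I\subset\{1,\dots,k\}\times G$. Projecting and collapsing gives a map from $B$ to the one-point compactification of $\mathbb C^I$. If $I=J\times G$, the cell is a sum of $|J|$ regular representations. The other cells are permuted freely. The skeletal filtration and the Thom isomorphism now show that $K_G(B)$ is generated over the representation ring by two kinds of classes: pullbacks of the Thom classes of the invariant cells, and classes induced from the trivial subgroup.

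The map $\Phi$ kills induced classes. The Thom class of the regular representation restricts on the fixed line to the Bott class times $\prod_{a=1}^{p-1}(1-\chi^a)$, and $\prod_{a=1}^{p-1}(1-\zeta^a)=p$. So $\Phi$ sends the Thom class belonging to $J\times G$ to $\pm\prod_{i\in J}y_i$. This proves the claim.

The subalgebra in question is isomorphic to the ring of Lemma~\ref{lem:arith}. Applying $\Phi$ to \eqref{eq:gysin}, we find that $1-\zeta^j\prod_i(1+y_i)$ divides $(1-\zeta)^m$ in this ring. Hence it divides $p^m$, contradicting that lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $G=\Z/p$, and choose $m$ with $2m\geq n$. By Lemma~\ref{lem:S3} and Proposition~\ref{prop:key}, there is a $G$-map $\cK\times\cL\to S^3$ such that $\ind\cL\geq n$ and $\cK$ has no $G$-map to $S(m\chi)$. Since $E_{2m-1}G$ does map to $S(m\chi)$, we have $\ind\cK\geq2m\geq n$. Since $S^3$ is a free $3$-dimensional complex, $\ind(\cK\times\cL)\leq3$. Passing to skeleta makes both indices equal to $n$.

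A general nice group $G$ has a central subgroup $H$ of prime order. Take $H$-complexes $\cK,\cL$ as above and induce them to $G$. Induction preserves the index \cite[Lemma 2]{Dan}. As $H$ is central, $(G\times_H\cK)\times(G\times_H\cL)$ is a disjoint union of copies of $G\times_H(\cK\times\cL)$. So it has index at most $3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We follow \cite{Dan}. Take $\cK,\cL$ from Theorem~\ref{thm:main}, or from \cite[Theorem 1]{Dan} if $G$ is not nice. The middle third of $\cK*\cL$ retracts equivariantly to $\cK\times\cL$, and the two outer thirds retract to $\cK\sqcup\cL$. Hence $\ind(\cK*\cL)\leq3+n+1$.
\end{proof}

For Theorem~\ref{thm:sharp} we again begin with groups of prime order.

\begin{lemma}\label{lem:sharp}
If $G=\Z/p$ and there is a $G$-map $f\colon\cK\times\cL\to S=E_2G$, then $\min\{\ind\cK,\ind\cL\}\leq2p+4$.
\end{lemma}

\begin{proof}
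The non-invariant components of a free $G$-complex form a subcomplex of index at most $0$. So we may assume that $\cK$ and $\cL$ are connected. Fix $x_0\in\cK$, $y_0\in\cL$ and a $G$-map $\gamma\colon C\to S$.

The polyhedron $\Map(G,S)$ has dimension $2p$, and its fixed set $\Delta$ is homeomorphic to $S$. Being a simply connected $2$-complex, $\Delta$ is covered by two open sets that are contractible in $\Delta$. Pull them back along an equivariant deformation retraction of a neighbourhood of $\Delta$. We obtain an invariant open cover $U_0,U_1,U_2$ of $\Map(G,S)$, in which $U_0$ is the complement of $\Delta$, and the inclusions of $U_1$ and $U_2$ are $G$-homotopic to the constant map at $\gamma|_G$.

Consider the $G$-map $\cK\to\Map(G,S)$ given by $x\mapsto(g\mapsto f(x,gy_0))$. After subdivision, $\cK$ is a union of invariant subcomplexes $\cK_0,\cK_1,\cK_2$, with $\cK_i$ mapping into $U_i$. Then $\ind\cK_0\leq2p$. Decompose $\cL=\cL_0\cup\cL_1\cup\cL_2$ in the same way, using $x_0$. If $\cK_1$ and $\cK_2$ both have index at most $1$, then $\ind\cK\leq2p+4$, and likewise for $\cL$. So suppose, after renumbering, that neither $\cK_1$ nor $\cL_1$ has a $G$-map to $C$.

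The homomorphism $H_1(\cK_1/G;\Z)\to G$ that classifies the covering then does not lift to $\Z$. So it takes the value $\zeta$ on a loop whose homology class is torsion. This loop lifts to a $G$-map $\alpha\colon C\to\cK_1$. The class $\alpha_*[C]\in H_1(\cK_1;\Z)$ is the transfer of the class of the loop, so it is torsion too. Choose $\beta\colon C\to\cL_1$ similarly. We claim that $f\circ(\alpha\times\beta)$ is $G$-homotopic to $\gamma\circ\pr_2$.

Since $\cL$ is connected, $\beta$ is $G$-homotopic in $\cL$ to a map $\beta'$ with $\beta'(1)=y_0$. By the choice of $U_1$, the two maps $f\circ(\mathrm{id}\times\beta')$ and $\gamma\circ\pr_2$ from $\cK_1\times C$ to $S$ can be made to agree on $\cK_1\times G$ by a $G$-homotopy. Let $J\subset C$ be the arc from $1$ to $\zeta$. On $\cK_1\times J$ the two maps then differ by a map $\cK_1\to\Omega S$. Its composite with $\alpha$ is null-homotopic, because $\pi_1(\Omega S)=\pi_2(S)$ is torsion-free abelian and $\alpha_*[C]$ is torsion. Thus $f\circ(\alpha\times\beta')$ and $\gamma\circ\pr_2$ become homotopic on $C\times J$ relative to $C\times\partial J$. This homotopy extends equivariantly to $C\times C$, proving the claim.

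By symmetry, $f\circ(\alpha\times\beta)$ is also $G$-homotopic to $\gamma\circ\pr_1$. A $G$-homotopy from $\gamma\circ\pr_1$ to $\gamma\circ\pr_2$ defines a $G$-map from the $3$-sphere $C*C$ to $E_2G$. This contradicts Dold's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $H\cong\Z/p$ be the central subgroup of prime order in $G$. There is an $H$-map $E_2G\to E_2H$. So Lemma~\ref{lem:sharp} gives an $H$-map from one factor, say $\cK$, to $E_{2p+4}H$. Its adjoint is a $G$-map from $\cK$ to the coinduced polyhedron $\Map_H(G,E_{2p+4}H)$. The group $H$ acts freely on this polyhedron and lies in every nontrivial subgroup of $G$, so $G$ acts freely as well. Its dimension is $(2p+4)|G|/p\leq4|G|$.
\end{proof}

Finally, Theorem~\ref{thm:three} rests on a secondary obstruction.

\begin{lemma}\label{lem:S2}
For $G=\Z/2$ and the antipodal sphere $S=S^2$ we have $N(S)\not\hto\widehat S$.
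\end{lemma}

\begin{proof}
Write $N=N(S)$, and regard $S$ as the invariant subspace of constant loops with constant fillings. Cohomology has coefficients in $\F_2$ unless stated otherwise, and $w$ is the generator of $H^1(BG)$.

\emph{Step 1: the cohomology of $(N,S)$.} Evaluation at $1\in C$ is a non-equivariant retraction $N\to S$ with homotopy fibre $Z=\Omega(S\langle3\rangle)\simeq\Omega(S^3\langle3\rangle)$. This is the circle bundle over $\Omega S^3$ whose Euler class is a generator. So $Z$ is $2$-connected, with $\pi_3Z=H_3(Z;\Z)=\Z/2$ and $H_4(Z;\Z)=0$. By the Serre spectral sequence, the only nonzero group $H_i(N,S;\Z)$ with $i\leq4$ is $H_3=\Z/2$. Thus $H^3(N,S)$ is spanned by a class $a$, and $H^4(N,S)$ is spanned by $Sq^1a$.

Consider the spectral sequence of $(N_{hG},S_{hG})$ over $BG$. The class $a$ lies in the bottom row, so it extends to the unique nonzero class $\tilde a\in H^3(N_{hG},S_{hG})$. Then $Sq^1a$ extends too. Hence $d_2\colon E_2^{0,4}\to E_2^{2,3}$ is zero, and $w^2\tilde a\neq0$.

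Put $(P,P_0)=((C\times N)_{hG},(C\times S)_{hG})$. This is a circle bundle over $(N_{hG},S_{hG})$ with mod $2$ Euler class $w^2$. By the Gysin sequence, integration along the fibre $H^4(P,P_0)\to H^3(N_{hG},S_{hG})$ is zero. Let $s\colon S^3\to Z\to N$ represent the generator of $\pi_3Z$. Over $S^3$, integration along the fibre is an isomorphism in this degree. By naturality,
\begin{equation}\label{eq:zero}
(\mathrm{id}\times s)^*\colon H^4(P,P_0)\longrightarrow H^4(C\times S^3,C\times\ast)\quad\text{is zero}.
\end{equation}

\emph{Step 2: the obstruction.} Suppose that $\varphi\colon N\hto\widehat S$. Since $\Map(\widehat S,\widehat S)\simeq\Map(S,\widehat S)$, the restriction of $\varphi$ to $S$ extends to $\psi\colon\widehat S\hto\widehat S$. The generator of $H^2(\widehat S)$ transgresses to $w^3\neq0$, so $\psi$ preserves it. Hence $\psi$ is a weak equivalence.

Let $\ev\colon C\times N\to S$ be the $G$-map $(z,f,\bar f)\mapsto f(z)$. The maps $\psi\circ\ev$ and $\varphi\circ\pr_2$ give two sections of a fibration over $P$ with fibre $\widehat S$, and we may assume that they agree on $P_0$. The groups $H^i(P,P_0;\pi_i\widehat S)$ vanish for $i\leq3$, by Step 1 and because $\pi_3\widehat S$, the group of $2$-adic integers, is torsion-free. So the sections can be made to agree on the relative $3$-skeleton. They then have a difference class in $H^4(P,P_0;\pi_4\widehat S)=H^4(P,P_0)$. By \eqref{eq:zero}, the two induced maps
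\[
(C\times S^3)/(C\times\ast)\simeq S^3\vee S^4\longrightarrow\widehat S
\]
are homotopic.

The one induced by $\varphi\circ\pr_2$ is null-homotopic, since $s$ has order $2$ and $\pi_3\widehat S$ is torsion-free. On the summand $S^4$, the other one is $\psi$ composed with the adjoint of $s$. That adjoint is the nonzero element of $\pi_4(S^2)$, and $\psi$ is a weak equivalence, so this map is essential. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:S2}, Proposition~\ref{prop:key} applies with $S=V=S^2$. After passing to skeleta, we obtain complexes with $\ind\cK=\ind\cL=3$ and $\ind(\cK\times\cL)\leq2$. A product of index at most $1$ has a factor of index at most $1$ \cite{Mat,Wro}, so equality holds. The last assertion follows from Theorem~\ref{thm:main} and the known cases $n\leq2$.
\end{proof}

\section{Open Problems}\label{sec:open}

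For a nice group, our results do not determine all the values $T_G(n)$ with $n\leq4|G|$. For $G=\Z/2$ the sequence begins $0,1,2,2$ and equals $3$ from $n=9$ on. The five values in between are each $2$ or $3$.

\begin{question}
Is $T_{\Z/2}(4)=3$?
\end{question}

The proof of Lemma~\ref{lem:S2} depends on the low homotopy groups of $S^2$, and we were not able to adapt it to odd primes.

\begin{question}
Is $T_{\Z/p}(3)=3$ when $p$ is an odd prime?
\end{question}

Finally, our counterexamples are not explicit.

\begin{question}
What is the least dimension of a pair of $\Z/2$-complexes of index $n$ whose product has index at most $3$? Can such a pair be described combinatorially?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ati} M. F. Atiyah, Characters and cohomology of finite groups, \emph{Publ. Math. IH\'ES} 9 (1961), 23--64.

\bibitem{BHM} T. Barthel, G. Heuts and L. Meier, A Whitehead theorem for periodic homotopy groups, \emph{Israel J. Math.} 241 (2021); arXiv:1811.04030.

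\bibitem{Bou} A. K. Bousfield, On the telescopic homotopy theory of spaces, \emph{Trans. Amer. Math. Soc.} 353 (2001), 2391--2426.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy Limits, Completions and Localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BD} V. Bui and H. R. Daneshpajouh, A topological version of Hedetniemi's conjecture for equivariant spaces, arXiv:2302.06178.

\bibitem{Cso} P. Csorba, \emph{Non-tidy Spaces and Graph Colorings}, Ph.D. thesis, ETH Z\"urich, 2005.

\bibitem{Dan} H. R. Daneshpajouh, On a weak form of the topological Hedetniemi conjecture, arXiv:2608.24487.

\bibitem{DKV} H. R. Daneshpajouh, R. Karasev and A. Volovikov, Hedetniemi's conjecture from the topological viewpoint, \emph{J. Combin. Theory Ser. A} 195 (2023), 105721.

\bibitem{Hed} S. T. Hedetniemi, \emph{Homomorphisms of graphs and automata}, Technical Report 03105-44-T, University of Michigan, 1966.

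\bibitem{Mato} J. Matou\v sek, \emph{Using the Borsuk--Ulam Theorem}, Springer, 2003.

\bibitem{Mat} T. Matsushita, $\Z_2$-indices and Hedetniemi's conjecture, \emph{Discrete Comput. Geom.} 62 (2019); arXiv:1710.05290.

\bibitem{McG} C. A. McGibbon, A note on Miller's theorem about maps out of classifying spaces, \emph{Proc. Amer. Math. Soc.} 124 (1996), 3241--3245.

\bibitem{Mil} H. Miller, The Sullivan conjecture on maps from classifying spaces, \emph{Ann. of Math.} 120 (1984), 39--87.

\bibitem{Nei} J. A. Neisendorfer, Localization and connected covers of finite complexes, \emph{Contemp. Math.} 181 (1995), 385--390.

\bibitem{Raa} S. Raanes, Counterexamples to the weak Hedetniemi conjecture, arXiv:2608.07818.

\bibitem{Seg} G. Segal, Equivariant $K$-theory, \emph{Publ. Math. IH\'ES} 34 (1968), 129--151.

\bibitem{Shi} Y. Shitov, Counterexamples to Hedetniemi's conjecture, \emph{Ann. of Math.} 190 (2019), 663--667.

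\bibitem{Sto} S. Stolz, The level of real projective spaces, \emph{Comment. Math. Helv.} 64 (1989), 661--674.

\bibitem{Wro} M. Wrochna, On inverse powers of graphs and topological implications of Hedetniemi's conjecture, \emph{J. Combin. Theory Ser. B} 139 (2019); arXiv:1712.03196.

\bibitem{Zei} J. A. Zeiss, Hedetniemi's conjecture for Shannon OR-capacity: counterexamples and asymptotic separation, arXiv:2610.41977.

\end{thebibliography}

\end{document}
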